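\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{notn}[theo]{Notation}
\newtheorem{rems}[theo]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\spec}{\rightsquigarrow}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sp}{Sp}

\title[Hyperelliptic curves of every genus on abelian surfaces]{Hyperelliptic curves of every genus on abelian surfaces in arbitrary characteristic}
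\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be any abelian surface over any algebraically closed field. We show that for every $g\geq 2$ there are infinitely many non-isomorphic hyperelliptic curves of genus $g$ that map birationally into $A$ and remain birational onto their images after every separable isogeny. We also determine the Zariski closure of this collection in moduli. It is the whole hyperelliptic locus in characteristic $0$, and it is the locus of $p$-rank at most $g-2+f$ when $A$ has $p$-rank $f$ in characteristic $p$. This extends a theorem of Gazaki and Love, who treated split surfaces over subfields of $\C$ and an unspecified infinite set of genera. Over $\overline{\F}_p$, the curves can be made to pass through any finite set of points.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p\geq 0$. For an abelian surface $A$ over $k$, the Albanese kernel $F^2(A)\subset\CH_0(A)$ is generated by the zero-cycles
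\[z_{a,b}=[a+b]-[a]-[b]+[0].\]
A conjecture of Beilinson \cite{Bei} predicts that $F^2(A)=0$ when $k=\overline{\Q}$. Gazaki and Love \cite[\S2]{GL} showed that it is enough to prove $z_{a,a}=0$ for all $a$, and that this holds whenever a nonzero multiple of $a$ lies on a hyperelliptic curve whose involution is induced by negation. This leads one to ask which hyperelliptic curves occur in $A$. Isogenies turn one such curve into many, so the curves of interest are those that isogenies cannot identify or collapse.

\begin{defn}
Let $H$ be a smooth hyperelliptic curve of genus $g\geq2$ with involution $\iota$. As in \cite{GL}, a morphism $f\colon H\to A$ is \emph{compatible} if it is birational onto its image and $f\circ\iota=-f$. We call $f$ \emph{stably compatible} if $\mu\circ f$ is compatible for every separable isogeny $\mu$ from $A$. Let $\HH_g$ be the hyperelliptic locus in the coarse moduli space $M_g$, and let $\HH_g(A)\subset\HH_g(k)$ be the set of curves admitting a stably compatible map to $A$.
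\end{defn}

The main construction of Gazaki and Love \cite[Theorem 1.3]{GL} shows that if $k$ embeds in $\C$ and $A$ is isogenous to a product of elliptic curves, then $\HH_g(A)$ is infinite for infinitely many $g$. Their argument locates the genus only within an interval, and they expect every $g\equiv2\pmod 4$ to occur. Our first theorem removes the restrictions on the field, the surface and the genus.

\begin{theo}\label{infinite}
For every abelian surface $A$ over an algebraically closed field and every $g\geq2$, the set $\HH_g(A)$ is infinite.
\end{theo}

We deduce this from a more precise statement. When $p>0$, define the \emph{defect} $e(X)$ of an abelian variety $X$ to be its dimension minus its $p$-rank. When $p=0$, set $e(X)=0$. Let $V_{g,e}\subset\HH_g$ be the closed set of curves whose Jacobian has defect at least $e$. A curve in $\HH_g(A)$ has $A$ as an isogeny factor of its Jacobian, so it lies in $V_{g,e(A)}$. There is no other algebraic constraint.

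\begin{theo}\label{main}
Let $A$ be an abelian surface over an algebraically closed field $k$, and let $g\geq 2$. The Zariski closure of $\HH_g(A)$ in $\HH_g$ is exactly $V_{g,e(A)}$, which has pure dimension $2g-1-e(A)$. In particular, $\HH_g(A)$ is Zariski dense in $\HH_g$ if and only if $p=0$ or $A$ is ordinary. For $k=\C$ it is dense in the classical topology.
\end{theo}

Most of the work is in positive characteristic, where we argue by induction on $g$ over $\overline{\F}_p$. We start with a curve of genus $g-1$ whose Jacobian contains an abelian surface, and glue two conjugate points. Since all points over $\overline{\F}_p$ are torsion, the generalized Jacobian of the nodal curve again contains an abelian surface. A Hilbert scheme estimate shows that the pair deforms, and the Manin--Mumford theorem shows that for a general choice of the node this deformation must smooth it. Finally, we prove that the surfaces in the resulting families vary enough to meet the isogeny class of $A$. The method applies to supersingular surfaces and to $p=2$.

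Over $\C$, hyperelliptic curves of prescribed genus on a general $(1,d)$-polarized surface were constructed by Knutsen, Lelli-Chiesa and Mongardi \cite{KLM}; for their enumeration see \cite{BOPY,BGS}. The rational curves on K3 surfaces found in \cite{CGL} also give hyperelliptic curves, without prescribing their genus. The characteristic zero case of Theorem~\ref{main} is a short application of the period method of Colombo and Pirola \cite{CP} (see \cite{ES,KU} for general forms), and we claim no novelty for that method. It is not available in characteristic $p$. There, density statements of this kind include Chai's theorem on ordinary Hecke orbits \cite{Chai}, which we use, the just-likely intersection theorem of \cite{GHS}, and recent theorems of Urbanik and Yang \cite{UY} on split Jacobians in $M_g$. The study of $p$-rank strata by induction through the boundary follows Glass--Pries \cite{GP} and Achter--Pries \cite{AP}.

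\subsection{Curves through prescribed points}
Bogomolov and Tschinkel \cite{BT} proved that over $\overline{\F}_p$ every point of an abelian surface lies on a hyperelliptic curve. Combining their idea with Theorem~\ref{main} lets us prescribe the genus.

\begin{cor}\label{points}
Let $A$ be an abelian surface over $\overline{\F}_p$, let $a_1,\dots,a_r\in A(\overline{\F}_p)$, and let $g\geq2$. The curves of genus $g$ admitting a stably compatible map to $A$ whose image contains $a_1,\dots,a_r$ are Zariski dense in $V_{g,e(A)}$.
\end{cor}

The same statement over $\overline{\Q}$ would imply Beilinson's conjecture for $A$. We do not prove it: over $\overline{\Q}$ our results give no control of the points through which the curves pass.

\begin{rems}
(1) Separability cannot be omitted when $p>0$. If $f$ is compatible and $\mu$ is the Frobenius isogeny, then $\mu(f(H))$ is birational to the Frobenius twist $H^{(p)}$, and only finitely many curves of genus $g$ satisfy $H\simeq H^{(p)}$. For the curves we construct this is the only thing that can go wrong. For an arbitrary isogeny $\mu$, the normalization of $\mu(f(H))$ is a Frobenius twist of $H$ (Lemma~\ref{birational}).

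(2) The images of two non-isomorphic curves under stably compatible maps stay distinct after separable isogenies. In characteristic $0$, they therefore satisfy no relation $m_1f_1(H_1)=m_2f_2(H_2)$ with $m_1m_2\neq0$.
\end{rems}

\subsection*{Higher dimensions}
A separable isogeny restricts to a separable isogeny from any abelian subvariety onto its image. So Theorem~\ref{infinite} holds for every abelian variety containing an abelian surface, which extends \cite[Theorem 3.2]{GL}. Some hypothesis is needed, since a very general complex abelian variety of dimension at least $3$ contains no hyperelliptic curve \cite{Pir}.

\section{Hyperelliptic curves and their Jacobians}

\begin{notn}
For a stable curve $C$, let $J_C=\Pic^0(C)$. The defect of a semiabelian variety is that of its abelian quotient. It is additive in exact sequences, invariant under isogeny, and does not decrease under specialization in a semiabelian scheme. An abelian surface has defect $2$ if and only if it is supersingular.

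A \emph{point} $y$ of the coarse moduli space $\Mbar_g$ of stable curves need not be closed. We write $\dim y$ for the dimension of its closure, and $C_y$, $J_y$ for the corresponding curve and Jacobian over an algebraic closure of the residue field $\kappa(y)$. There is a finite surjective cover of $\Mbar_g$ carrying a stable curve which induces the covering map \cite[2.24]{dJ}.
\end{notn}

We use the following description of the $p$-rank strata. It is due to Glass and Pries \cite[\S2]{GP} for odd $p$, and follows from Pries--Zhu \cite[Corollary 1.3]{PZ} and purity \cite[1.6]{Oo74} for $p=2$.

\begin{theo}\label{strata}
Let $p>0$ and $0\leq e\leq g$. Then $V_{g,e}$ is nonempty of pure dimension $2g-1-e$, and the curves of defect exactly $e$ are dense in it.
\end{theo}

From now on $e\in\{0,1,2\}$, with $e=0$ if $p=0$.

\subsection{Specialization of abelian subvarieties}\label{specialization}
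An abelian subvariety of a semiabelian variety is the closure of its prime-to-$p$ torsion. So no new ones appear when an algebraically closed ground field is enlarged.

Let $x\in\overline{\{y\}}$ in $\Mbar_g$. There is a stable curve $\mathcal C$ over a discrete valuation ring $R$ whose generic and closed points map to $y$ and $x$. Suppose an abelian subvariety $X_y\subset J_y$ has potentially good reduction over $R$. After enlarging $R$, it is the generic fiber of an abelian scheme $\mathcal X$, and its inclusion extends to a homomorphism $\mathcal X\to\Pic^0_{\mathcal C/R}$ \cite[I.2.7]{FC}. This is injective on the prime-to-$p$ torsion of the special fiber. Its image $X_x\subset J_x$ is therefore isogenous to the reduction of $X_y$. When two pairs are related in this way we write
\[(y,X_y)\spec(x,X_x).\]
We always have $e(X_y)\leq e(X_x)$. If $C_y$ is smooth, then reducing a complement of $X_y$ also gives
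\begin{equation}\label{semicont}
e(J_y/X_y)\leq e(J_x/X_x).
\end{equation}

\subsection{Nodal curves}
Let $H$ be hyperelliptic of genus $g-1\geq2$, and let $P\in H$ with $P\neq\iota P$. Write $C(H,P)$ for the stable curve obtained by identifying $P$ with $\iota P$. For an irreducible subvariety $Z\subset\HH_{g-1}$, the curves $C(H,P)$ with $H\in Z$ form an irreducible constructible set $D(Z)\subset\Mbar_g$ of dimension $\dim Z+1$.

One more family is needed when $p=2$. Let $E$ be the supersingular curve $y^2+y=x^3$. For nonzero $P,Q\in E$, let $C(P,Q)$ be obtained from two copies of $E$ by gluing $P$ to $Q$ and $-P$ to $-Q$. These curves form an irreducible constructible set $D_E\subset\Mbar_3$ of dimension $2$.

In both cases there is an extension
\[0\to\mathbb G_m\to J_C\to B\to0.\]
For $C(H,P)$ we have $B=J_H$, and the extension class $c\in B^\vee\simeq B$ is $[P]-[\iota P]$ up to sign. For $C(P,Q)$ we have $B=E^2$ and $c=\pm(2P,-2Q)$.

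\begin{lem}\label{extension}
Every abelian subvariety of $J_C$ maps to $B$ with finite kernel. An abelian subvariety $X'\subset B$ is the image of an abelian subvariety of $J_C$ if and only if the image of $c$ in $X'^\vee$ is torsion.
\end{lem}

\begin{proof}
The first claim holds because $\mathbb G_m$ is affine. Thus $X'$ is such an image if and only if the extension splits after pullback along some isogeny $\psi\colon X\to X'$. This happens if and only if $\psi^\vee$ kills the image of $c$.
\end{proof}

For $X'\subset J_H$, let $\theta_{X'}\colon H\to X'^\vee$ send $P$ to the image of $[P]-[\iota P]$. If $w$ is a fixed point of $\iota$, then $[P]-[\iota P]=2([P]-[w])$ in $J_H$. So the image of $\theta_{X'}$ contains $0$ and generates $X'^\vee$.

\begin{prop}\label{boundary}
Let $g\geq3$, let $S$ be an irreducible component of $V_{g,e}$, and let $\overline S$ be its closure in $\Mbar_g$. Then $\overline S$ contains a set $D$ of dimension $\dim S-1$ of one of the following forms:
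\begin{enumerate}
\item[(a)] $D=D(S')$ for an irreducible component $S'$ of $V_{g-1,e}$;
\item[(b)] $D=D_E$, where $(p,g,e)=(2,3,2)$.
\end{enumerate}
\end{prop}

The proof is a computation with binary forms, given in Appendix~\ref{appendix}.

\subsection{Primitive curves}
Call a smooth curve of genus at least $2$ \emph{primitive} if it has no separable morphism of degree greater than $1$ onto a curve of genus at least $2$. Frobenius twists of primitive curves are primitive.

\begin{lem}\label{birational}
Let $H$ be a primitive hyperelliptic curve, $w$ a fixed point of $\iota$, and $\phi\colon J_H\to A$ a surjective homomorphism onto an abelian surface. Put $f(P)=\phi([P]-[w])$. Then $f\circ\iota=-f$, and for every isogeny $\mu$ from $A$ the normalization of $\mu(f(H))$ is a Frobenius twist of $H$ (or $H$ itself if $p=0$). If $d\phi\neq0$, then $f$ is stably compatible.
\end{lem}

\begin{proof}
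The relation $[P]+[\iota P]\sim2[w]$ gives $f\circ\iota=-f$. The curve $\mu(f(H))$ contains $0$ and generates a surface, so its normalization $H'$ has genus at least $2$. The map $H\to H'$ is a power of Frobenius followed by a separable map, and the latter is an isomorphism by primitivity. If $d\phi\neq0$ and $\mu$ is separable, then $d(\mu\circ f)\neq0$, since $H^0(J_H,\Omega^1)\to H^0(H,\Omega^1)$ is bijective. The power of Frobenius is then trivial.
\end{proof}

\begin{lem}\label{primitive}
There is a dense open subset of $V_{g,e}$ consisting of primitive curves of defect exactly $e$.
\end{lem}

\begin{proof}
By Riemann--Hurwitz, a morphism violating primitivity has degree at most $g-1$ and target of genus less than $g$. Hence every curve of genus $2$ is primitive, and in general the primitive curves form a constructible set. By Theorem~\ref{strata}, it suffices to show that $J_\eta$ is simple when $g\geq3$ and $\eta$ is the generic point of a component $S$.

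Let $y$ be the generic point of the set $D$ of Proposition~\ref{boundary}. In case (a), the point $P$ is generic on $H$, so $\theta_{X'}(P)$ is not torsion for any $X'\neq0$. In case (b), the class $c$ is generic on $E^2$. In both cases Lemma~\ref{extension} shows that $J_y$ contains no nonzero abelian subvariety. Suppose $J_\eta$ is isogenous to a product of two nonzero abelian varieties. Under a specialization from $\eta$ to $y$ their toric ranks add up to $1$, so one of them has good reduction. It specializes to a nonzero abelian subvariety of $J_y$, a contradiction.
\end{proof}

\section{Producing Jacobians with a given factor}

Let $\Sigma_g(A)\subset\HH_g(k)$ be the set of curves whose Jacobian surjects onto $A$. This section is devoted to the following theorem.

\begin{theo}\label{factor}
For every abelian surface $A$ over $k$ and every $g\geq2$, the set $\Sigma_g(A)$ is Zariski dense in $V_{g,e(A)}$. For $k=\C$ it is dense in the classical topology.
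\end{theo}

We treat $p=0$ first. For $p>0$, the main step is Proposition~\ref{key}, and the proof is completed in \S\ref{endfactor}.

\subsection{Characteristic zero}
Let $k=\C$, and let $H_0\colon y^2=F(x)$ be any hyperelliptic curve of genus $g$. Let $\{H_t\}_{t\in U}$ be its universal hyperelliptic deformation, where $U$ is an arbitrarily small ball of dimension $2g-1$. We look for $t\in U$ with $H_t\in\Sigma_g(A)$.

The triples $(t,\omega,\omega')$, with $\omega,\omega'$ independent holomorphic forms on $H_t$, form a complex manifold of dimension $4g-1$. Taking cohomology classes gives a holomorphic map $\Pi$ from it to
\[\mathcal Q=\{(\xi,\xi')\in H^1(H_0,\C)^2:\ \xi,\xi'\text{ independent},\ \xi\cup\xi'=0\},\]
which is a manifold of the same dimension. Put $\omega_1=dx/y$ and $\omega_2=x^{g-1}dx/y$. Consider a tangent vector at $(0,\omega_1,\omega_2)$ killed by $d\Pi$. Its Kodaira--Spencer class annihilates $\omega_i\cdot H^0(H_0,\Omega^1)$ for $i=1,2$. These products span the forms $x^j\,dx^2/y^2$ with $0\leq j\leq2g-2$, which span the cotangent space of $U$. So the vector is tangent to the fiber $t=0$, on which $\Pi$ is linear and injective. Thus $\Pi$ is a local isomorphism at $(0,\omega_1,\omega_2)$.

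A polarization gives a symplectic form $\psi$ on $H^1(A,\Q)$ for which $H^{1,0}(A)$ is isotropic and $\sqrt{-1}\,\psi(\eta,\overline{\eta'})$ is a positive Hermitian form on $H^{1,0}(A)$. Choose a basis $\eta_1,\eta_2$ of $H^{1,0}(A)$ whose Gram matrix is $(\sqrt{-1}\int\omega_i\wedge\overline\omega_j)$. Then $\eta_i\mapsto\omega_i$, $\overline\eta_i\mapsto\overline\omega_i$ defines a symplectic embedding $j_0\colon H^1(A,\R)\to H^1(H_0,\R)$. The group $\Sp_{2g}(\R)$ acts transitively on such embeddings, one of them is rational, and $\Sp_{2g}(\Q)$ is dense in $\Sp_{2g}(\R)$. So there are rational symplectic embeddings $j$ arbitrarily close to $j_0$. For these, $(j\eta_1,j\eta_2)$ lies in $\mathcal Q$ and hence in the image of $\Pi$. Then $j$ is an injective morphism of rational Hodge structures $H^1(A)\to H^1(H_t)$ for some $t\in U$, and $H_t\in\Sigma_g(A)$.

For general $k$ of characteristic $0$, we may replace $k$ by a countable algebraically closed field of definition of $A$, embedded in $\C$. Any nonempty open subset of $\HH_g$ defined over $k$ contains a complex curve whose Jacobian surjects onto $A_\C$. Spreading out and specializing gives such a curve over $k$ in the same open set. This proves Theorem~\ref{factor} for $p=0$.

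\subsection{Splitting loci}
From here through \S\ref{induction} the ground field is $\F=\overline{\F}_p$. Fix $e$, and for each $g\geq2$ fix an open set $T_g\subset V_{g,e}$ as in Lemma~\ref{primitive}.

\begin{defn}
A \emph{splitting} of a stable curve $C$ is an abelian surface $X\subset J_C$ with $e(J_C/X)=0$. For smooth $C$, let $u_X\in\End(J_C)\otimes\Q$ be the Rosati-symmetric idempotent with image $X$. The \emph{exponent} of $X$ is the least $m\geq1$ with $mu_X\in\End(J_C)$. Let $T_g(m)\subset T_g$ be the set of points admitting a splitting of exponent dividing $m$.
\end{defn}

\begin{prop}\label{key}
For every $g\geq2$, the union of the $(3-e)$-dimensional irreducible components of the sets $T_g(m)$, $m\geq1$, is Zariski dense in $V_{g,e}$.
\end{prop}

We first show that the exponent, including its $p$-part, is constant in families.

\begin{lem}\label{exponent}
\begin{enumerate}
\item Let $(y,X_y)\spec(x,X_x)$ with $x,y\in T_g$. Then $X_y$ is a splitting if and only if $X_x$ is, and in that case their exponents agree.
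\item A smooth curve has finitely many splittings of exponent dividing $m$, and $T_g(m)$ is closed in $T_g$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Neither $e(X)$ nor $e(J/X)$ decreases under specialization, and their sum is $e$ at both points. This gives the first claim.

Let $X\subset J$ be a splitting. The $p$-divisible group of $J$ is the product of its \'etale, multiplicative and local-local parts. On the last, $u_X$ is the identity, because $J/X$ is ordinary. The first two are dual under the principal polarization, and $u_X$ is self-adjoint. Hence $mu_X\in\End(J)$ if and only if $mu_X$ preserves the Tate module $T_\ell J$ for every prime $\ell$, where $T_pJ$ is the Tate module of the \'etale part. Specialization takes $u_{X_y}$ to $u_{X_x}$ and is an isomorphism on each $T_\ell$. For $\ell=p$ this uses that the two $p$-ranks agree.

(2) The endomorphism $v=mu_X$ satisfies $v=v^\dagger$ and $v^2=mv$, so it is bounded for the positive definite form $\operatorname{Tr}(vv^\dagger)$. There are finitely many such $v$, and in a family they are parametrized by a scheme of finite type. Thus $T_g(m)$ is constructible. By (1) it is stable under specialization in $T_g$.
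\end{proof}

The next estimate applies to singular curves as well as smooth ones.

\begin{lem}\label{hilbert}
Let $W\subset\Mbar_g$ be closed and irreducible, let $x\in W(\F)$, and let $X\subset J_x$ be an abelian surface. There is a pair $(z,X_z)\spec(x,X)$ with $z\in W$ and
\[\dim z\geq\dim W-2(g-2).\]
\end{lem}

\begin{proof}
Take an integral finite cover of $W$ carrying a stable curve, and let $\widetilde W$ be an affine neighborhood of a point over $x$. The relative $\Pic^0$ is a quasi-projective semiabelian scheme $G\to\widetilde W$ \cite[9.4, Theorem 1]{BLR}. The normal bundle $N$ of $X$ in $J_x$ is trivial of rank $g-2$. By the standard estimate for Hilbert schemes \cite[Theorem I.2.15]{Kol}, an irreducible component $Y$ of $\operatorname{Hilb}(G/\widetilde W)$ through $[X]$ satisfies
\[\dim Y\geq\dim W+h^0(N)-h^1(N)=\dim W-(g-2).\]
Let $z\in W$ be the image of the generic point of $Y$.

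Choose a complete discrete valuation ring $R$ and a map $\operatorname{Spec}R\to Y$ taking the generic point to that of $Y$ and the closed point to $[X]$. The corresponding subscheme $\mathcal Y\subset G_R$ is smooth and projective over $R$, so it has a section $a$ lifting $0\in X$. By \cite[Theorem 6.14 and Corollary 6.4]{MFK}, the translate $\mathcal Y-a$ is an abelian subscheme. Its geometric generic fiber is an abelian surface $X_z\subset J_z$, defined over $\overline{\kappa(z)}$, and $(z,X_z)\spec(x,X)$. The generic fiber of $\mathcal Y$ is determined by the image of $a$ in $J_z/X_z$. Hence $\dim Y\leq\dim z+g-2$.
\end{proof}

\subsection{Rigidity and torsion points}
For $e\leq1$, let $\cA_{2,e}$ be the locus of defect at least $e$ in the moduli space $\cA_2$ of principally polarized abelian surfaces. It is irreducible of dimension $3-e$; for $e=1$ this is the irreducibility of non-supersingular Newton strata \cite[Theorem A]{CO}. The next lemma is a form of Pirola's rigidity theorem \cite{Pir} (see also \cite{dJO}). The proof uses Shioda's argument for uniruled surfaces \cite{Sh74}.

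\begin{lem}\label{rigid}
Let $e\leq1$, and let $X$ be a splitting of a point $z\in T_g$. Let $\xi\in\cA_{2,e}$ be the moduli point of a principally polarized surface isogenous to $X$. Then $\dim z\leq\dim\xi\leq3-e$.
\end{lem}

\begin{proof}
The principally polarized surface has a model $A_0$ over $K_0=\overline{\kappa(\xi)}$. We show that $H=C_z$ is defined over $K_0$. Lemma~\ref{birational} gives a map $f$ from $H$ to a base change of $A_0$, with $f\circ\iota=-f$. Spread it out to a family of smooth curves over a $K_0$-variety, whose total space maps to $A_0$. If this map is not dominant, then $f(H)$ is defined over $K_0$. So is its normalization, a Frobenius twist of $H$, and hence so is $H$.

Suppose the map is dominant. It remains so after pulling back the family to a suitable smooth affine curve $U$. Let $Y^\circ\to U$ be this family, and $Y$ its minimal regular model over the smooth completion of $U$. The involution $\iota$ extends to $Y$, and we get a surjective morphism $\rho\colon Y\to A_0$ with $\rho\circ\iota=-\rho$.

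Fix $\ell\neq p$. Since $\iota$ acts by $-1$ on $H^1$ of the fibers and $U$ is affine, the Leray spectral sequence shows that $H^2(Y^\circ,\Q_\ell(1))^\iota$ is spanned by the class of an invariant ample divisor on $Y$. The kernel of restriction from $Y$ to $Y^\circ$ is spanned by components of fibers. Thus $H^2(Y,\Q_\ell(1))^\iota$ is spanned by divisors. It contains $\rho^*H^2(A_0,\Q_\ell(1))$, and applying $\rho_*$ shows that $A_0$ has Picard number $6$. Then $H^2_{\rm cris}(A_0)=\bigwedge^2H^1_{\rm cris}(A_0)$ is purely of slope $1$, so $A_0$ is supersingular. This contradicts $e\leq1$.
\end{proof}

We also need the Manin--Mumford theorem in characteristic $p$ for torsion of all orders, proved by Pink--Roessler \cite{PR} and Scanlon \cite{Sca}. For a curve $Y$ of geometric genus at least $2$ in an abelian surface $B$ over an algebraically closed extension of $\F$, it says the following. If $Y$ contains infinitely many torsion points, then there is an isogeny from $B$ to an abelian surface defined over $\F$ which takes a translate of $Y$ to a curve defined over $\F$.

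\begin{lem}\label{torsion}
Let $H$ be a primitive hyperelliptic curve that is not defined over $\F$, and let $X'\subset J_H$ be an abelian surface. Then $\theta_{X'}(P)$ is torsion for only finitely many $P\in H$.
\end{lem}

\begin{proof}
Otherwise the image of $\theta_{X'}(H)$ under some isogeny is a translate of a curve defined over $\F$. By Lemma~\ref{birational} its normalization is a Frobenius twist of $H$, so $H$ is defined over $\F$.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}\label{induction}
We use induction on $g$. For $g=2$ we have $T_2(1)=T_2$, which has pure dimension $3-e$.

Let $g\geq3$ and let $S$ be a component of $V_{g,e}$. Let $N\subsetneq S$ be any closed subset containing $S\setminus T_g$ and the intersections of $S$ with the other components. We must find a $(3-e)$-dimensional component of some $T_g(m)$ that meets $S\setminus N$.

Put $\partial S=\overline S\setminus S$, and let $D\subset\partial S$ be given by Proposition~\ref{boundary}. Since $\dim D=\dim S-1$, its closure is a component of $\partial S$. On the other hand, $\overline N\cap\partial S=\overline N\setminus N$ has dimension at most $\dim S-2$. So $D$ contains a nonempty set $D^\circ$ which is open in $\partial S$ and disjoint from $\overline N$.

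\medskip\noindent\textbf{Step 1: Choice of a nodal curve.}
We find $x\in D^\circ(\F)$ and a splitting $X\subset J_x$ such that
\begin{equation}\label{star}
y\in\partial S\ \text{ and }\ (y,X_y)\spec(x,X)\quad\Longrightarrow\quad\dim y\leq2-e.
\end{equation}
Any such $y$ lies in $D^\circ$, because $D^\circ$ is open in $\partial S$.

In case (b), take any $x\in D^\circ(\F)$. Its extension class is torsion, so Lemma~\ref{extension} gives an abelian surface $X\subset J_x$, which is a splitting. If $C_y=C(P,Q)$ and $J_y$ contains an abelian surface, the same lemma shows that $P$ and $Q$ are torsion. Then $\dim y=0$, as required.

In case (a), the normalizations of the curves in $D^\circ$ include a dense open subset of $S'$. By induction, some $T_{g-1}(m)$ has a component $Z'\subset S'$ of dimension $3-e$ such that $D(Z')$ meets $D^\circ$. Let $\zeta$ be the generic point of $Z'$. Call a point of $\Mbar_g$ \emph{bad} if it is represented by a curve $C(C_\zeta,P)$ such that $\theta_{X'}(P)$ is torsion for some splitting $X'$ of $C_\zeta$ of exponent dividing $m$. The curve $C_\zeta$ is primitive, and it is not defined over $\F$ because $3-e\geq1$. By Lemmas~\ref{exponent} and~\ref{torsion} there are finitely many bad points. Each has dimension $3-e$, whereas $\dim D(Z')=4-e$.

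We can therefore choose a closed point $x=[C(H,P)]\in D(Z')\cap D^\circ$ such that
\begin{itemize}
\item $x$ is not in the closure of a bad point, and
\item $x'=[H]$ lies on no component of $T_{g-1}(m)$ other than $Z'$.
\end{itemize}
Let $X'\subset J_H$ be a splitting of exponent dividing $m$. The point $\theta_{X'}(P)$ is defined over $\F$, so it is torsion. By Lemma~\ref{extension}, $X'$ is the image of an abelian surface $X\subset J_x$, and $X$ is a splitting.

Now let $(y,X_y)$ be as in \eqref{star}, and write $C_y=C(H_y,P_y)$. The node persists over the valuation ring, so the family can be simultaneously normalized. This gives $(y',X'_y)\spec(x',X')$, where $y'=[H_y]\in S'$ and $X'_y$ is the image of $X_y$. As $T_{g-1}$ is open, it contains $y'$. By Lemma~\ref{exponent}, $X'_y$ is a splitting of exponent dividing $m$. The second condition on $x$ then forces $y'\in Z'$. By Lemma~\ref{extension}, $\theta_{X'_y}(P_y)$ is torsion, so $P_y$ is defined over $\overline{\kappa(y')}$. Hence $\dim y=\dim y'\leq3-e$. If equality held, then $y'=\zeta$ and $y$ would be bad, contrary to the first condition on $x$. This proves \eqref{star}.

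\medskip\noindent\textbf{Step 2: Smoothing.}
Lemma~\ref{hilbert}, applied to $\overline S$, gives $(z,X_z)\spec(x,X)$ with
\[\dim z\geq(2g-1-e)-2(g-2)=3-e.\]
By \eqref{star}, $z$ is not in $\partial S$. Since $x\notin\overline N$, we have $z\in S\setminus N\subset T_g$. By \eqref{semicont}, $X_z$ is a splitting. Let $m_1$ be its exponent, and let $Z$ be a component of $T_g(m_1)$ containing $z$. Then $Z\subset S$, $Z\not\subset N$, and $\dim Z\geq3-e$.

\medskip\noindent\textbf{Step 3: The dimension of $Z$.}
If $e\leq1$, then $\dim Z=3-e$ by Lemma~\ref{rigid}. Let $e=2$. The closure $\overline Z$ contains $x$, and on a finite cover the boundary of $\Mbar_g$ is the support of a Cartier divisor. So there is a point $y\in\overline Z\cap\partial S$, specializing to $x$, with $\dim y\geq\dim Z-1$.

A splitting at the generic point of $Z$ is supersingular. A supersingular surface is isogenous to the square of a supersingular elliptic curve over $\F$ \cite[Theorem 4.2]{Oo74}, so it has potentially good, supersingular reduction at every valuation. We can thus specialize this splitting to a surface $X_y\subset J_y$, and then to a supersingular surface in $J_x$. The latter maps to zero in $J_x/X$, which has defect $0$, and so it equals $X$. Now \eqref{star} gives $\dim y=0$. Hence $\dim Z=1$, which completes the induction.\qed

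\subsection{Isogeny classes}
We return to an arbitrary algebraically closed field $k$ of characteristic $p>0$. The ordinary case of the next lemma is Chai's theorem. The other case is a known instance of the Hecke orbit problem, for which we give a short argument valid for all $p$. It follows Chai's use of real multiplication.

\begin{lem}\label{hecke}
Let $A/k$ be an abelian surface of defect $e\leq1$. The set $I(A)$ of principally polarized surfaces isogenous to $A$ is Zariski dense in $(\cA_{2,e})_k$.
\end{lem}

\begin{proof}
Let $W$ be the closure of the nonempty set $I(A)$. The Frobenius automorphism of $k$ preserves $I(A)$, so $W$ is defined over $\F_p$. We view it over $\F$. It is stable under the prime-to-$p$ Hecke correspondences, as these preserve $I(A)$ and are finite \'etale on the moduli stack. It contains an $\F$-point $X$ of defect exactly $e$. If $e=0$ we are done, because the prime-to-$p$ Hecke orbit of an ordinary point is Zariski dense \cite{Chai}.

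Let $e=1$. It suffices to show that $\dim W\geq2$. Let $Y$ be any principally polarized surface of $p$-rank one. If $Y$ is simple, then $\End(Y)\otimes\Q$ embeds in $\End(T_pY)\otimes\Q=\Q_p$ and is a field. Otherwise $Y$ is isogenous to the product of an ordinary and a supersingular elliptic curve. In both cases the symmetric endomorphisms are central. Let $i(Y)$ be the index of the center of $\End(Y)$ in its maximal order.

Suppose that $T_\ell Y\otimes\Q=U_1\perp U_2$ for some $\ell\neq p$, and that a central endomorphism $\alpha$ preserves both summands and is not a scalar on $U_1$. For $\gamma\in\Sp(U_1)$, let $Y_\gamma$ be the Hecke translate with Tate module $\gamma T_\ell Y$. We claim that
\begin{equation}\label{unbounded}
i(Y_\gamma)\text{ is unbounded as $\gamma$ varies.}
\end{equation}
Indeed, $i(Y_\gamma)\alpha$ preserves $\gamma T_\ell Y$. If the indices were bounded, the conjugates $\gamma^{-1}\alpha\gamma$ would be $\ell$-adically bounded. Along a unipotent one-parameter subgroup they are polynomial in the parameter, so they would be constant. Then $\alpha$ would commute with $\Sp(U_1)$ and be a scalar on $U_1$.

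We apply this twice. First, $X$ has complex multiplication by Tate's theorem, so it has a non-scalar symmetric endomorphism $v$ with quadratic minimal polynomial $\chi$. Choose $\ell\neq p$ such that $\chi$ splits over $\Q_\ell$, and let $U_1,U_2$ be the eigenspaces of $v$. If $X$ is simple, let $\alpha$ generate its quartic endomorphism field. If not, let $U_1$ belong to the ordinary factor and let $\alpha$ be a complex multiplication of that factor. By \eqref{unbounded}, the $X_\gamma$ give infinitely many points of $W$. Each of them has $p$-rank one and a non-scalar symmetric endomorphism killed by $\chi$, since $v$ commutes with $\gamma$. These conditions are constructible, so they hold at some non-closed point $\xi\in W$.

Second, apply \eqref{unbounded} to the surface at $\xi$, with $U_2=0$ and $\alpha$ its symmetric endomorphism. The invariant $i$ depends only on the point of $\cA_2$, so we obtain infinitely many distinct Hecke translates of $\xi$. They are non-closed points of $W$, and therefore $\dim W\geq2$.
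\end{proof}

\subsection{Proof of Theorem~\ref{factor} for $p>0$}\label{endfactor}
Let $e=e(A)$. By Proposition~\ref{key}, it is enough to show that $\Sigma_g(A)\cap Z_k$ is dense in $Z_k$ for each $(3-e)$-dimensional component $Z$ of a set $T_g(m)$.

If $e=2$, then $Z(\F)\subset\Sigma_g(A)$, because all supersingular surfaces over $k$ are isogenous \cite[Theorem 4.2]{Oo74}.

If $e\leq1$, take a principally polarized surface isogenous to a splitting at the generic point of $Z$, and spread it out. We obtain an irreducible variety $\widetilde Z$, dominant and generically finite over $Z$, and a principally polarized abelian surface over $\widetilde Z$ which is a quotient of the relative Jacobian. Since $\dim Z=3-e$, Lemma~\ref{rigid} shows that the moduli map $\widetilde Z\to\cA_{2,e}$ is dominant. By Lemma~\ref{hecke}, the preimage of $I(A)$ is dense in $\widetilde Z_k$. Its image in $Z_k$ is dense and lies in $\Sigma_g(A)$.\qed

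\section{From isogeny factors to compatible maps}

\subsection{Separability}
In characteristic $p$, every homomorphism from a given Jacobian to $A$ may have zero differential. The next lemma deals with this.

\begin{lem}\label{separable}
Let $p>0$, and let $J$ be an abelian variety which surjects onto an abelian surface $A$.
\begin{enumerate}
\item If $A$ is supersingular, there is a surjection $J\to A$ with nonzero differential.
\item Otherwise, for all large $n$, there is a surjection $J^{(p^n)}\to A$ with nonzero differential.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi\colon J\to A$ be a surjective homomorphism.

(1) Dividing $J$ by the reduced identity component of $\ker\phi$ gives a smooth surjection $J\to A'$ onto a supersingular surface. Fix a supersingular elliptic curve $E$. Every supersingular surface is the quotient of $E^2$ by a subgroup scheme which is trivial or isomorphic to $\alpha_p$ (\cite{Oo75} and \cite[Theorem 3.5]{Sh79}). Applying this to $A$ and to the dual of $A'$, we get isogenies $\psi\colon E^2\to A$ and $\psi'\colon A'\to E^2$ with nonzero differentials. The group $\operatorname{GL}_2(\Z)$ acts on $E^2$, and its image spans $\End_k(\operatorname{Lie}E^2)$. So $\psi\gamma\psi'$ has nonzero differential for some $\gamma\in\operatorname{GL}_2(\Z)$.

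(2) Since $A$ has positive $p$-rank, $\phi$ is nonzero on the multiplicative part of $J[p^\infty]$. Let $p^a$ be the exact power of $p$ dividing it there. The iterated Verschiebung $V^n\colon J^{(p^n)}\to J$ is an isomorphism on multiplicative parts. For large $n$ it kills the $p^a$-torsion of the \'etale and local-local parts. Then $\phi\circ V^n=p^a\phi_n$ for a surjection $\phi_n\colon J^{(p^n)}\to A$ which is not divisible by $p$ on the multiplicative part. A homomorphism between powers of $\mu_{p^\infty}$ is a matrix over $\Z_p$, and its differential is the reduction of that matrix modulo $p$. Hence $d\phi_n\neq0$.
\end{proof}

\subsection{Proof of Theorems~\ref{infinite} and~\ref{main}}
Let $W$ be the Zariski closure of $\HH_g(A)$. We have seen that $W\subset V_{g,e(A)}$. By Theorem~\ref{factor} and Lemma~\ref{primitive}, the primitive curves in $\Sigma_g(A)$ are Zariski dense in $V_{g,e(A)}$, and classically dense if $k=\C$. Let $H$ be one of them. It remains to show that $H\in W$.

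If $p=0$ or $A$ is supersingular, there is a surjection $J_H\to A$ with nonzero differential. Then $H\in\HH_g(A)$ by Lemma~\ref{birational}. This also gives the statement over $\C$.

Otherwise, Lemmas~\ref{separable} and~\ref{birational} give $H^{(p^n)}\in\HH_g(A)$ for all large $n$. Let $W_n$ be the closure of $\{H^{(p^j)}:j\geq n\}$. The Frobenius automorphism of $k$ induces a Zariski homeomorphism $\sigma$ of $\HH_g(k)$, and $\sigma W_n=W_{n+1}\subset W_n$. This descending chain stabilizes, and since $\sigma$ is bijective it is constant. For large $n$ we conclude that $H\in W_0=W_n\subset W$.

This proves Theorem~\ref{main}. Theorem~\ref{infinite} follows because $2g-1-e(A)\geq1$.\qed

\subsection{Proof of Corollary~\ref{points}}
We use the argument of Anderson--Indik \cite{AI}, Bogomolov--Tschinkel \cite{BT} and Poonen \cite{Poo}. Let $H\in\HH_g(A)$. After translating by a $2$-torsion point, a stably compatible map has the form $f(P)=\phi([P]-[w])$, with $\phi\colon J=J_H\to A$ surjective. Choose $b_i\in J(\F)$ with $\phi(b_i)=a_i$. Let $\Lambda$ consist of $p$ and the primes dividing the orders of the $b_i$. Choose a finite field $\F_q$ over which $H$, $w$ and the $b_i$ are defined, and let $\Gamma$ be the $\Lambda$-primary part of $J(\F_q)$.

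Only finitely many points $b$ satisfy $\ell b\in\Gamma$ for some $\ell\in\Lambda$. So for every large prime $n$, the $\Lambda$-primary part of $J(\F_{q^n})$ is still $\Gamma$. For a nontrivial character $\chi$ of $J(\F_{q^n})$, Weil's bound gives
\[\Bigl|\sum_{P\in H(\F_{q^n})}\chi([P]-[w])\Bigr|\leq(2g-2)q^{n/2}.\]
Apply this to the characters of the fixed quotient $\Gamma$. For large prime $n$, orthogonality yields points $P_i$ with $[P_i]-[w]=b_i+c_i$, where the order of $c_i$ is prime to $\Lambda$. Choose an integer $N$ which is $1$ modulo $p$ and modulo the orders of the $b_i$, and $0$ modulo the orders of the $c_i$. Then $Nf(P_i)=a_i$. Multiplication by $N$ is separable, so $Nf$ is stably compatible. The corollary now follows from Theorem~\ref{main}.\qed

\appendix
\section{Boundary computations}\label{appendix}

We prove Proposition~\ref{boundary}. Recall that $g\geq3$ and $e\leq2$. If $p=0$, then $S=\HH_g$, and $\overline S$ contains $D(\HH_{g-1})$ by letting two branch points collide.

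\subsection{Odd characteristic}
Let $\PP_n$ be the projective space of binary forms of degree $n$. For $F\in\PP_{2h+2}$, let $e(F)$ be the dimension of the nilpotent part of the $p$-linear operator $\xi\mapsto F^{(p-1)/2}\xi^p$ on $H^1(\PP^1,\cO(-h-1))$. This operator is Frobenius on $H^1(\cO)$ of the curve $y^2=F$. So for squarefree $F$, the number $e(F)$ is the defect of the Jacobian. Let $W_{h,j}\subset\PP_{2h+2}$ be the closed set where $e(F)\geq j$.

Let $h\geq1$, $l\in\PP_1$ and $G\in\PP_{2h}$. Multiplication by $l$ gives an exact sequence
\[0\to k\to H^1(\cO(-h-1))\to H^1(\cO(-h))\to0\]
which intertwines the operators of $l^2G$ and $G$. On the first term the operator is zero exactly when $G$ vanishes at the zero of $l$. Hence
\begin{equation}\label{defectformula}
e(l^2G)=\begin{cases}e(G)&\text{if }l\nmid G,\\ e(G)+1&\text{if }l\mid G.\end{cases}
\end{equation}
We deduce that $\dim W_{h,j}\leq2h+2-j$, and that the non-squarefree forms in $W_{h,j}$ have dimension at most $2h+1-j$. This is clear if $h=0$ or $j=0$. In general the second bound follows from \eqref{defectformula} and the first bound for $h-1$. The squarefree forms are handled by Theorem~\ref{strata} when $h\geq2$, and by the finiteness of the supersingular $j$-invariants when $h=1$.

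The fibers of the map from squarefree forms to $\HH_g$ are the three-dimensional $\operatorname{PGL}_2$-orbits. Let $\widehat S\subset W_{g,e}$ be the closure of a component of the preimage of $S$ that dominates $S$. It has codimension $e$ in $\PP_{2g+2}$. Consider the finite map
\[\nu\colon\PP_1\times\PP_{2g}\to\PP_{2g+2},\qquad(l,G)\mapsto l^2G.\]
Its image is the discriminant hypersurface, which does not contain $\widehat S$. So $\nu^{-1}(\widehat S)$ is nonempty of pure dimension $d=2g+1-e$, and $\nu^*[\widehat S]$ is a sum of its components with positive multiplicities. If $\alpha,\beta$ are the hyperplane classes of the two factors, then $\nu^*[\widehat S]$ is a multiple of $(2\alpha+\beta)^e$. Put $\tau=\beta^d-2e\alpha\beta^{d-1}$. Since $\alpha^2=\beta^{2g+1}=0$, we get
\[\tau\cdot\nu^*[\widehat S]=0.\]

The locus $\{l\mid G\}$ is isomorphic to $\PP_1\times\PP_{2g-1}$. On it $\beta=\alpha+\gamma$, where $\gamma$ is the hyperplane class of $\PP_{2g-1}$, and so
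\[\tau=\gamma^d+(2g+1-3e)\,\alpha\gamma^{d-1}.\]
Here $2g+1-3e>0$. On a $d$-dimensional subvariety of this locus, $\gamma^d$ and $\alpha\gamma^{d-1}$ are nonnegative, and they are not both zero because $\alpha+\gamma$ is ample. So $\tau$ is positive on every such subvariety. It follows that some component $I$ of $\nu^{-1}(\widehat S)$ is not contained in $\{l\mid G\}$.

By \eqref{defectformula}, $I\subset\PP_1\times W_{g-1,e}$. The dimension bounds force $I=\PP_1\times W$, where $W$ has dimension $2g-e$ and its general member is squarefree. The squarefree forms in $W$ then dominate a component $S'$ of $V_{g-1,e}$. For such a form $G$ and for $l\nmid G$, the curve $y^2=l^2G$ is $C(H,P)$, where $H$ is $y^2=G$ and $P$ lies over the zero of $l$. Since $l^2G\in\widehat S$, we conclude that $D(S')\subset\overline S$.

\subsection{Characteristic two}
A hyperelliptic curve of genus $g$ has a smooth model $y^2+hy=F$, where $h$ and $F$ are binary forms of degrees $g+1$ and $2g+2$. Its \emph{type} is the partition of $g+1$ given by the multiplicities of the zeros of $h$. A zero of multiplicity $m$ corresponds to a pole of order $2m-1$ in a reduced Artin--Schreier equation. By \cite[Corollary 1.3]{PZ}, the components of $V_{g,e}$ are the closures of the loci of a fixed type with $g+1-e$ parts. Let $\lambda$ be the type of $S$.

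Suppose $\lambda$ has a part equal to $1$. Deleting it gives the type of a component $S'$ of $V_{g-1,e}$. Let $H\colon y^2+hy=F$ have this type, and let $l\nmid h$ be a linear form. The curve $y^2+lhy=l^2F$ is $C(H,P)$, with $P$ over the zero of $l$. It belongs to the family $y^2+lhy=F_1$, where $F_1$ runs through all forms of degree $2g+2$. The general member of this family is smooth of type $\lambda$. Hence $D(S')\subset\overline S$.

If $\lambda$ has no part equal to $1$, then $g+1\geq2(g+1-e)$. This forces $g=3$, $e=2$ and $\lambda=(2,2)$. Consider the family
\[y^2+y=u^3+au+v^3+bv,\qquad uv=t,\]
completed by one smooth point over each of $u=\infty$ and $v=\infty$. For $t\neq0$ the fiber is smooth of type $(2,2)$. For $t=0$ it consists of the elliptic curves $y^2+y=u^3+au$ and $y^2+y=v^3+bv$, glued along their pairs of points over $u=0$ and $v=0$. For $P=(x_0,y_0)$ on $E\colon y^2+y=x^3$, the substitution
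\[x=u+x_0,\qquad y\mapsto y+y_0+\sqrt{x_0}\,u\]
takes $E$ to $y^2+y=u^3+(x_0^2+\sqrt{x_0})u$, with $\pm P$ lying over $u=0$. So every $C(P,Q)$ occurs as a special fiber, and $D_E\subset\overline S$. Finally, $\dim D_E=2=\dim S-1$.\qed

\end{document}
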